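# Steenrod operations and the basic classes of four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Donaldson invariants of a 4-manifold with $b_1=0$ and $b^+>1$ up to one rational number for each basic class, without assuming simple type. Every basic class satisfies $K^2\ge 2\chi+3\sigma$, and the manifold has simple type exactly when equality holds for all of them. This answers a question of Kronheimer and Mrowka. It also proves the formula of Moore and Witten, apart from the identification of its coefficients with Seiberg–Witten invariants. The proof applies the Steenrod operation $\mathcal P^1$ to compactified instanton moduli spaces, at all large primes.

## 1. Introduction

Let $X$ be a closed, connected, oriented smooth 4-manifold with $b_1=0$ and $b^+$ odd, with a fixed homology orientation. When $b^+\ge3$, its Donaldson invariants are linear maps
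$$D^w:\mathbb A(X)=\mathbb Q[x]\otimes\operatorname{Sym}H_2(X;\mathbb Q)\to\mathbb Q,\qquad w\in H^2(X;\mathbb Z).$$
The point class $x$ has degree 4 and the elements of $H_2$ have degree 2. Both are represented by slant products of $-\frac14p_1$, as in [16]. The manifold has *simple type* if $D^w$ vanishes on multiples of $x^2-4$. In that case Kronheimer and Mrowka [15, 16] (see also [9]) proved that
$$D^w\big((1+x/2)e^h\big)=e^{Q(h)/2}\sum_K(-1)^{(w^2+K\cdot w)/2}a_Ke^{K\cdot h},$$
where $Q$ is the intersection form and $K$ runs over finitely many *basic classes*. They asked in [15] whether basic classes always satisfy $K^2=2\chi+3\sigma$, and what happens without simple type.

The strongest general result is due to Muñoz [19, 21]. He defined basic classes without the simple type hypothesis and found the shape of the invariants, leaving one unknown polynomial for each class. Moore and Witten [18] had predicted these polynomials on physical grounds, and Muñoz lists both their degrees and their coefficients as open conjectures [21, §1]. The equality $K^2=2\chi+3\sigma$ is also part of Witten's conjecture [23]. That conjecture is known for projective surfaces [13]. For manifolds of Seiberg–Witten simple type, Feehan and Leness [8] deduce it from their cobordism formula [7], which rests on a gluing hypothesis.

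We determine each of Muñoz's polynomials up to a scalar, and in doing so answer the question about $K^2$. The Seiberg–Witten equations are not used. Section 4 reduces the theorem to a family of congruences, which are proved in sections 5–7.

## 2. Statement of results

Let $a=(x-2)-\frac1{32}(x-2)^2+\cdots$ be the power series solution of
$$4(x^2-4)\,a''+a=0.\tag1$$
Define series $\tau=1+\cdots$ and $q=(x-2)+\cdots$ by
$$\tau=\frac x2-\frac a{4a'},\qquad \frac{q'}q=\frac4{(x^2-4)\,a'^2}.\tag2$$
Put $\chi_h=(\chi+\sigma)/4$. For a characteristic vector $K$ in $H^2(X;\mathbb Z)/\text{torsion}$, put
$$G_K=a^{\chi_h-1}\,(a')^{1-\chi/2}\Big(\frac{x^2-4}4\Big)^{\sigma/8}q^{-K^2/8},\qquad \Theta_K=\exp\Big(\frac{\tau Q(h)}2+\frac{K\cdot h}{a'}\Big).\tag3$$
Each factor of $G_K$ is read as a power of $x-2$ times a series beginning with 1. Thus $G_K=(x-2)^{-1-d(K)}(1+\cdots)$, where
$$d(K)=\tfrac18(K^2-2\chi-3\sigma)\in\mathbb Z.$$

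**Theorem 1.** *Suppose $b_1(X)=0$ and $b^+(X)\ge3$ is odd. Then every basic class satisfies $K^2\ge2\chi+3\sigma$. There are non-zero rational numbers $n_K$, one for each basic class, such that for all $w$*
$$D^w(e^{h+\lambda x})=\Phi(h,\lambda)+i^{\,w^2+3\chi_h}\,\Phi(ih,-\lambda),\tag4$$
*where*
$$\Phi(h,\lambda)=\sum_K(-1)^{(w^2+K\cdot w)/2}\,n_K\operatorname*{Res}_{x=2}\,G_K\,e^{\lambda x}\,\Theta_K\,dx .$$
*In particular, $X$ has simple type if and only if $K^2=2\chi+3\sigma$ for every basic class $K$.*

The term of $\Phi$ belonging to $K$ is $e^{2\lambda+Q(h)/2+K\cdot h}$ times a polynomial of degree exactly $d(K)$ in $\lambda$. This gives the last assertion. It also makes the genus bound explicit.

**Theorem 2.** *Let $X$ be as in Theorem 1 and let $K$ be a basic class. Let $\Sigma\subset X$ be a connected embedded surface of genus $g\ge1$. Suppose that $\Sigma\cdot\Sigma>0$, or that $\Sigma\cdot\Sigma=0$ and $\Sigma$ has odd pairing with some integral class. Then*
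$$2g-2\ \ge\ \Sigma\cdot\Sigma+|K\cdot\Sigma|+\tfrac12(K^2-2\chi-3\sigma).$$

Indeed, Muñoz [20, Theorem 1.7] proves this inequality with the last term replaced by four times the degree in $\lambda$ of the polynomial belonging to $K$. So Theorem 2 follows from Theorem 1.

## 3. Examples

If $d(K)=0$, the pole is simple and the term of $K$ is $\pm n_Ke^{2\lambda+Q/2+K\cdot h}$. This recovers the formula of [15], with $a_K=2n_K$. For the $K3$ surface the only basic class is $0$, and $n_0=1/2$. For any manifold of simple type, Theorem 1 says that each basic class is the first Chern class of an almost complex structure, modulo torsion.

A basic class with $d(K)=1$, if one exists, contributes
$$\pm n_K\Big(\lambda+\frac{Q(h)}8+\frac{K\cdot h}{16}+\frac{7\chi+9\sigma+12}{128}\Big)e^{2\lambda+Q(h)/2+K\cdot h}.$$
The constant term in the bracket was previously undetermined.

The theorem can also establish simple type. If the invariants of $X$ are polynomials in $Q$ and a class $\kappa$ with $\kappa^2=2\chi+3\sigma>0$, then the basic classes have the form $r\kappa$, and Theorem 1 gives $|r|\ge1$. If in addition a surface of positive square and genus $g\ge1$ satisfies $2g-2=\Sigma\cdot\Sigma+\kappa\cdot\Sigma$ with $\kappa\cdot\Sigma>0$, then Theorem 2 gives $|r|\le1$. So $X$ has simple type, with no basic classes other than $\pm\kappa$.

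## 4. Structure of the proof

We start from Muñoz's theorem [21, §1]. It says that (4) holds with
$$\Phi=\sum_K(-1)^{(w^2+K\cdot w)/2}\operatorname*{Res}_{x=2}\,g_K\,e^{\lambda x}\,\Theta_K\,dx.\tag5$$
Here the $K$ are finitely many characteristic vectors, and each $g_K$ is a Laurent series, independent of $w$, with a pole at $x=2$. (Muñoz writes the coefficients in $\Theta_K$ as $\pi/2\mathbf K$ and $2\mathbf E/\mathbf K-1$, using complete elliptic integrals with parameter $m=(2-x)/4$. These equal $1/a'$ and $\tau$, since $a'=2\mathbf K/\pi$ and $a=-\frac{16}\pi(\mathbf E-(1-m)\mathbf K)$.) Our task is to find the polar part of $g_K$.

Choose a basis $e_i$ of $H_2(X;\mathbb Z)/\text{torsion}$. Let $Q_{ij}$ be the intersection matrix, let $Q^{ij}$ be its inverse, and write $\partial_i=\partial/\partial e_i$. Define operators on $\mathbb A(X)$ by
$$\Omega=\sum Q^{ij}e_ie_j,\qquad N=\sum e_i\partial_i,\qquad \Delta=\sum Q_{ij}\partial_i\partial_j,\qquad H=\Omega-xN+\Delta .$$
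For a function $A(x)$, put
$$R_A=A\,\partial_x+2A''\,(H+x)+\chi_h\,(A'-4xA'').\tag6$$

**Proposition 3.** *For every prime $p\ge11$ there is a polynomial $A_p\in\mathbb F_p[x]$ of degree $(p+1)/2$, satisfying (1), with the following property. For $X$ as in Theorem 1, any $w$, and any integral $z\in\mathbb A(X)$,*
$$D^w(R_{A_p}z)\equiv0\pmod p$$
*for all sufficiently large $p$.*

The source of this congruence is simple. The class $c=-\frac14p_1$ of the universal bundle satisfies $\mathcal P^1c=\pm2c^{(p+1)/2}$, while $(\mathcal P^1c)/[X]=0$ by the Cartan formula. The work lies in showing that bubbling corrects the first identity by universal terms.

The form of $R_A$ was suggested by the Virasoro constraints for sheaves on surfaces [1, 2]. Passing from Steenrod operations at all large primes to a statement in characteristic zero has a precedent in quantum cohomology [3].

To use the proposition we need a calculation.

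**Lemma 4.** *Let $a$ be any non-zero solution of (1) in a field of formal Laurent series, and let $\tau,q,G_K,\Theta_K$ satisfy (2) and (3). For a Laurent series $g$, define a functional by $\varphi_g(f(x)e^h)=\operatorname{Res}fg\,\Theta_K\,dx$. Then*
$$\varphi_g\big(R_a(fe^h)\big)=-\operatorname{Res}\,f\,\Theta_K\,aG_K\,(g/G_K)'\,dx.$$

*Proof.* Put $s=a/4a'=x/2-\tau$. Equation (1) gives
$$(x^2-4)\,a''/a'=-s,\qquad (x^2-4)\,\tau'=\tfrac14(x^2-4)-s^2.\tag7$$
On generating functions in $h$, the operators $\Omega$, $N$, $\Delta$ act as the Laplacian of $Q$, the Euler operator, and multiplication by $Q(h)$. So $H$ multiplies $\Theta_K$ by
$$(\tau^2-x\tau+1)Q(h)+(2\tau-x)\frac{K\cdot h}{a'}+\frac{K^2}{a'^2}+\tau b_2 .$$
By (7), the first two terms equal $-2(x^2-4)\,\partial_x\log\Theta_K$. Using (1) again,
$$\varphi_g\big(R_a(fe^h)\big)=\operatorname{Res}\,g\,\big(a\,(f\Theta_K)'+\Upsilon f\Theta_K\big)\,dx,$$
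where
$$\Upsilon=2a''\big(K^2/a'^2+\tau b_2+x-2\chi_hx\big)+\chi_ha'.$$
Since $b_2/2+1-2\chi_h=-\sigma/2$, we find
$$\frac\Upsilon a=\chi_h\frac{a'}a-\frac{K^2}8\frac{q'}q+\frac{\sigma x}{4(x^2-4)}-\frac{b_2}2\frac{a''}{a'}=\frac{(aG_K)'}{aG_K}.$$
Now integrate by parts. ∎

*Proof of Theorem 1, given Proposition 3.* Let $D^+$ be the functional with generating function $\Phi$. By (5), there is an $n$ such that $D^w$ kills multiples of $(x^2-4)^n$. Choose $\eta\in\mathbb Z[\frac12][x]$ congruent to $1$ modulo $(x-2)^{n+1}$ and to $0$ modulo $(x+2)^{n+1}$. Then $D^+(z)=D^w(\eta z)$, and $\eta'$ is divisible by $(x^2-4)^n$. Applying Proposition 3 to $\eta z$ gives $D^+(R_{A_p}z)\equiv0$ for large $p$.

For a series $\sum\alpha_j(x-2)^j$, equation (1) reads
$$(2j-1)^2\alpha_j+16j(j+1)\alpha_{j+1}=0.$$
Since $A_p$ is non-zero and has degree less than $p$, it agrees modulo $(x-2)^p$ with a non-zero multiple of the reduction of $a$. The rational number $D^+(R_az)$ involves only the first $n+2$ coefficients of $a$. It is therefore divisible by all large primes, and so
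$$D^+(R_az)=0\quad\text{for all }z.$$

Apply Lemma 4 to each term of (5). The resulting terms are polynomials in $h$ times distinct exponentials, so they vanish separately. Putting $h=0$ and varying $f$, we see that $aG_K(g_K/G_K)'$ has no pole.

The series $aG_K$ has order $-d(K)$, so $(g_K/G_K)'$ has order at least $d(K)$. Hence $g_K/G_K$ is a constant $n_K$ plus terms of order at least $d(K)+1$. In other words, $g_K-n_KG_K$ has no pole. Since $g_K$ has a pole, $n_K\ne0$ and $d(K)\ge0$. Finally, the $n_K$ are rational, because $\Phi$ and the linearly independent residues in Theorem 1 all have rational Taylor coefficients. ∎

## 5. Families of ideal instantons

In sections 5 and 6, $p$ is an odd prime and cohomology is Čech cohomology with $\mathbb F_p$ coefficients. Dimension means cohomological dimension. Suppose a compact space contains an oriented $n$-manifold as an open subset whose complement has dimension at most $n-2$. Then it has a fundamental class, that is, an integration map on $H^n$.

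A *family* over a locally compact metrizable space $Y$ consists of:

- a bundle $\pi:W\to Y$ of oriented Riemannian 4-manifolds;
- a closed set $Z\subset W$ of *bubbles*, finite in each fibre, with positive integer weights;
- a principal $SO(3)$ bundle $P\to W\setminus Z$, with finite-energy anti-self-dual connections $\nabla_y$ along the fibres.

The metrics and connections vary continuously in $C^\infty_{\rm loc}$. Let $\nu_y$ be the Chern–Weil form of $-\frac14p_1$ for $\nabla_y$, plus the weighted point masses at the bubbles. We require that these measures vary weakly continuously.

**Lemma 5.** *Every family has a class $c\in H^4(W)$, natural under pull-back and under fibrewise open embeddings. It equals $-\frac14p_1(P)$ if $Z$ is empty, and it evaluates to the total mass of $\nu_y$ on a closed fibre. Adding weight $j$ along a section adds $j$ times the Thom class of that section.*

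*Proof.* We construct a class in the relative cohomology $H^4(W,P)$ of the map $P\to W$. With coefficients in $\mathbb Z[\frac12]$, the group $SO(3)$ is a homology 3-sphere. As $Z_y$ is finite, it follows that $H_i(W_y,P_y)=0$ for $i<4$.

Both $\pi$ and the projection $\varpi:P\to Y$ are topological submersions with oriented fibres. By Verdier duality [14, Ch. III],
$$H^4(W,P)=\operatorname{Hom}(\mathcal C,\mathbb F_p[4]),\qquad \mathcal C=\operatorname{cone}\big(R\varpi_!\mathbb F_p[7]\to R\pi_!\mathbb F_p[4]\big).$$
The stalks of $\mathcal C$ compute $H_*(W_y,P_y)$, so its cohomology lies in degrees $\le-4$. Thus $H^4(W,P)=\operatorname{Hom}(\mathcal H^{-4}\mathcal C,\mathbb F_p)$. Concretely, a class in $H^4(W,P)$ is the same as a collection of classes in the groups $H^4(W_y,P_y)$ whose values are locally constant when a relative cycle is transported to nearby fibres.

A relative integral cycle is a smooth 4-chain $S$ in $W_y$ together with a 3-cycle $T$ in $P_y$ covering $\partial S$. Assign to it the number
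$$\nu_y(S)-\int_T\operatorname{CS}(\nabla_y),$$
where CS is the Chern–Simons form on $P_y$. By removal of singularities, $\nabla_y$ extends over $Z_y$. The number is the value of the relative class $-\frac14p_1$ of the extended bundle, plus an integer from the bubbles, so it lies in $\frac14\mathbb Z$. It varies continuously with $y$, since $\partial S$ avoids the bubbles. It is therefore locally constant and defines a class in $H^4(W,P)$.

Let $c$ be the image of this class in $H^4(W)$. The stated properties hold because relative classes are determined by their restrictions to the fibres. ∎

Now let $X$ have $b_1=0$ and odd $b^+\ge1$, and suppose $w$ is odd on some spherical class. Assume $p$ does not divide the order of the torsion of $H^2(X;\mathbb Z)$. For a generic metric, all the moduli spaces $M_k$, indexed by $k=-\frac14p_1$, are regular and consist of irreducible connections [16, §2]. They have dimension $8k-6\chi_h$.

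The space $\bar M_k=\bigsqcup_jM_{k-j}\times\operatorname{Sym}^jX$ of ideal instantons is compact and has a fundamental class. It carries a family with $W=\bar M_k\times X$. Write the Künneth decomposition of its class as
$$c=x+\sum e_i\times e^i+k\,\omega.\tag8$$
Here $e^i$ is the dual basis and $\omega$ generates $H^4(X)$, and we use the letters $x,e_i$ also for the corresponding classes on $\bar M_k$. Then
$$D^w(z)\equiv\langle z,[\bar M_k]\rangle\pmod p.\tag9$$

To see this, recall that $D^w$ of a monomial is, up to a power of 2, a count of the points of $M_k\cap\bigcap\mathcal V_i$. Each $\mathcal V_i$ is defined by restricting connections to a neighbourhood of a surface or point. Let $O_i\subset\bar M_k$ be the open set with no bubble in the closure of that neighbourhood. On $O_i$, the corresponding slant product of $c$ comes from the class of $\mathcal V_i$ in $H^*(O_i,O_i\setminus\mathcal V_i)$. By exactness it has a compatible lift to $H^*(\bar M_k,O_i\setminus\mathcal V_i)$. The usual dimension count [6, §9.2] says that the product of these lifts is supported on the finite set $M_k\cap\bigcap\mathcal V_i$. This proves (9).

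## 6. The contribution of bubbles

Keep these assumptions, and suppose that $X$ has an almost complex structure, with Chern classes $c_1,c_2$. Define
$$\iota_j:\bar M_{k-j}\times X\to\bar M_k\times X,\qquad \iota_j(\nabla,y)=(\nabla+j\delta_y,\ y).$$

**Proposition 6.** *There are homogeneous polynomials $F_j\in\mathbb F_p[c,c_1,c_2]$ of degree $2p+2-8j$, depending only on $p$ and $j$, with $F_0=\pm2c^{(p+1)/2}$, such that*
$$\big\langle(\mathcal P^1c)\,z,\ [\bar M_k\times X]\big\rangle=\sum_{j\ge0}\big\langle\iota_j^*(F_jz),\ [\bar M_{k-j}\times X]\big\rangle$$
*for all $z\in H^*(\bar M_k\times X)$, whenever $\dim M_k<8(p-1)$.*

We remove the bubbles at $y$ one weight at a time, starting with the largest. The construction is a topological form of deformation to the normal cone, combined with Lerman's cut [17]. Since only fundamental classes are compared, gluing is needed only for a single smooth bubble.

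### The induction

Let $B\subset\mathbb C^2$ be the open unit ball. A *$\Gamma$-family* is a family on $Y\times B$, with $Y$ compact and all metrics Euclidean at the origin, together with an action of a compact connected Lie group $\Gamma$. The group acts on $B$ through a homomorphism to $U(2)$, whose Chern classes we call $c_1,c_2$. Applying Lemma 5 to finite approximations of the Borel construction gives $c\in H^4_\Gamma(Y)$. Let $Y_j\subset Y$ be the closed set where the weight at the origin is at least $j$.

The *moduli family* has $\Gamma=U(2)$ and $Y=\bar M_k\times\operatorname{Fr}$, where Fr is the unitary frame bundle of $X$. We pull back to $B$ by the exponential map, after scaling the metric suitably. Here $Y_j/\Gamma=\bar M_{k-j}\times X$, and by naturality $c$ is the class (8).

Put $n=\dim M_k+4$. Starting from the moduli family, we shall construct $\Gamma$-families $Y=Y^{(l)}$ for $l=p-2,\dots,0$, with the following properties.

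**(a)** $Y_{l+1}$ is empty, and all stabilizers are finite of order prime to $p$.

**(b)** For $j\le l$, the space $Y_j/\Gamma$ contains $Y_j^*=M_{k-j}\times X$ as an open set, with complement of dimension at most $n-8j-2$. Over a neighbourhood of $Y_j^*$ in $Y/\Gamma$, the family is the moduli family rescaled by a positive continuous function.

The moduli family has these properties for $l=p-2$, by the bound on $\dim M_k$. They imply that $H^*_\Gamma(Y_j)=H^*(Y_j/\Gamma)$ and that there is a fundamental class $[Y_j]$. We shall prove by upward induction on $l$ that
$$\langle(\mathcal P^1c)z,[Y_0]\rangle=\sum_{j\le l}\langle F_jz,[Y_j]\rangle\qquad\text{for all }z\in H^*_\Gamma(Y).\tag{10}$$
The case $l=p-2$ is the proposition.

When $l=0$, the class $c$ is $-\frac14p_1$ of an $SO(3)$ bundle. On the maximal torus we can write $c=-v^2$, so $\mathcal P^1c=-2v^{p+1}=\pm2c^{(p+1)/2}$. This starts the induction.

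### The local model

Let $U_m$ be the space of ideal instantons of total charge $m\ge1$ on $\mathbb C^2$, framed at infinity. Its smooth instantons form a connected $8m$-manifold, whose complement has codimension 4. The group $SO(3)\times U(2)$ acts on $U_m$. Dilation contracts $U_m$ equivariantly to the *vertex*, which is the flat connection with weight $m$ at the origin.

Put $\phi(v)=1/(1+|v|^2)$. Define the *scale* $\varepsilon(b)$ of $b\in U_m$ to be zero at the vertex, and elsewhere by
$$\int\phi(v/\varepsilon)\,d\nu_b=m-\tfrac12 .$$
It is continuous and homogeneous. It is also proper, since a bound on $\varepsilon$ prevents a unit of charge from escaping to infinity. Adding $j\delta_0$ identifies $U_m$ with the locus of weight at least $j$ in $U_{m+j}$, and preserves $\varepsilon$.

*Away from the vertex, the central circle of $U(2)$ has stabilizers of order at most $m+1$.* Suppose $\zeta$ fixes $b$. If $b$ has a bubble off the origin, the orbit of that bubble shows that $\zeta$ has order at most $m$.

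Otherwise $\zeta$ fixes a smooth framed instanton of charge between $1$ and $m$. Let $(B_1,B_2,I,J)$ be its ADHM data [4]. There is an automorphism $g$ with
$$gB_ig^{-1}=\zeta B_i,\qquad gI=I,\qquad Jg^{-1}=\zeta^2J.$$
By stability, the ADHM vector space is spanned by words of length $r\le m-1$ in the $B_i$ applied to the image of $I$. On such a vector $g$ acts by $\zeta^r$. Since $J\ne0$, we have $\zeta^{r+2}=1$ for one of these $r$. This proves the claim.

### Rescaling

Let $Y=Y^{(l)}$ with $l\ge1$. Along $Y_l$, subtracting $l\delta_0$ leaves continuously varying measures with no atom at the origin. By Uhlenbeck's regularity theorem, the connections then extend continuously over the origin. Let $P_o\to Y_l$ be the bundle of fibres at the origin.

By compactness, choose $r>0$ and a radial cut-off $\psi$, equal to 1 on $|v|\le r$, such that $\psi\nu_y$ has mass within $\frac14$ of $l$ for all $y$ near $Y_l$. For such $y$, put $\varepsilon(y)=0$ if $y\in Y_l$, and otherwise define $\varepsilon(y)$ by
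$$\int\phi(v/\varepsilon)\,\psi\,d\nu_y=l-\tfrac12.$$
Off $Y_l$, the integral increases strictly with $\varepsilon$, from at most $l-1$ to more than $l-\frac14$. On $Y_l$ it is always at least $l$. So $\varepsilon$ is well defined and continuous. Altering it away from $Y_l$, we obtain an invariant function $\varepsilon:Y\to[0,1)$ vanishing exactly on $Y_l$.

Define
$$\mathcal K=\{(y,t)\in Y\times\mathbb C:\ 0<|t|\le1,\ \varepsilon(y)\le|t|\}\ \sqcup\ C,\qquad C=P_o\times_{SO(3)}\{b\in U_l:\varepsilon(b)\le1\}.$$
Set $t=0$ on $C$. Let $\rho:\mathcal K\to[0,1]$ be $\varepsilon(y)/|t|$ on the first part and $\varepsilon(b)$ on $C$.

To $(y,t)$ attach the pull-back of the ideal connection $y$ by $v\mapsto tv$, with the metric divided by $|t|^2$. To a point of $C$ attach the restriction of $b$ to $B$. The group $\Gamma'=\Gamma\times S^1$ acts, where $\zeta\in S^1$ sends $(t,v)$ to $(\zeta^{-1}t,\zeta v)$ and rotates $b$.

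We topologize $\mathcal K$ as follows. Extend $P_o$ to a neighbourhood of $Y_l$. Extend also its identification with $P$ along the sphere $|v|=r$, which on $Y_l$ is given by radial transport. For small $t$, the annulus $2|t|\le|v|\le r$ has mass at most $\frac34/(1-\frac15)<1$, so it contains no bubble. Radial transport therefore turns a frame in $P_o$ into a frame of the rescaled connection at the point $(2,0)$.

On $C$, use the frame at $(2,0)$ obtained by radial transport from infinity. Convergence in $\mathcal K$ means convergence of $y$ and $t$, together with Uhlenbeck convergence of these framed ideal connections on $|v|<3$. By unique continuation, these data determine a point of $C$.

*The space $\mathcal K$ is a compact $\Gamma'$-family, and $\rho$ is continuous.* Suppose $t_i\to0$. Passing to a subsequence, $y_i$ converges to a point of $Y_l$, and the rescaled connections converge to an ideal instanton $b$ on $\mathbb C^2$. The charge of $b$ is an integer between $l-\frac12$ and $l+\frac14$, so it equals $l$. Passing to the limit in the equation for $\varepsilon(y_i)$ gives $\varepsilon(y_i)/|t_i|\to\varepsilon(b)$. After a further subsequence the frames converge. This proves compactness and the continuity of $\rho$.

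Parallel transport from the frame supplies local trivializations, so the attached connections form a family. Since $b$ has charge $l$, the energy in the neck $R|t_i|\le|v|\le1/R$ tends to zero as $i\to\infty$ and then $R\to\infty$. Curvature decays exponentially into a neck of small energy [6, §7.3]. Hence the limiting identification of $P_o$ with the fibre of $b$ at infinity is independent of the ray used. This makes the action of $\Gamma'$ continuous.

Now define
$$Y'=Y^{(l-1)}=\rho^{-1}(1),$$
with the group $\Gamma'$. Its weights at the origin are less than $l$. The circle acts freely where $t\ne0$, and with stabilizers of order at most $l+1<p$ where $t=0$. So (a) holds.

The map $Y'/\Gamma'\to Y/\Gamma$ is a homeomorphism away from $Y_l$, where it only rescales the family. The part of $Y'_j/\Gamma'$ over $Y_l$ has dimension at most
$$(n-8l)+8(l-j)-2=n-8j-2.$$
So (b) holds too.

### The cobordism

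Consider the compact $\Gamma'$-family
$$V=\{(\kappa,s)\in\mathcal K\times\mathbb C:\ \rho(\kappa)+|s|=1,\ \ t(\kappa)\bar s\in\mathbb R_{\ge0}\},$$
where the circle acts on $s$ as it does on $t$. Its stabilizers are again finite of order prime to $p$. It contains three closed subfamilies:
$$\{|t|=1\}=Y\times S^1,\qquad\{s=0\}=Y',\qquad\Pi=\{t=0\}.$$
For $j<l$, the space $\Pi_j/S^1$ is a bundle over $Y_l$ with fibre
$$\hat U_{l-j}=\{(b,s)\in U_{l-j}\times\mathbb C:\varepsilon(b)+|s|=1\}/S^1 .$$
This fibre has a fundamental class of dimension $8(l-j)$. We claim that, as functionals on $H^*_{\Gamma'}(V_j)$,
$$[Y_j]=[Y'_j]+[\Pi_j]\qquad(j<l).\tag{11}$$

Where $s\ne0$, use the circle to make $s$ positive and $t$ real. Let $\Pi_j^*\subset\Pi_j/\Gamma'$ consist of the points over $Y_l^*$ where $s\ne0$ and $b$ is a smooth instanton plus $j\delta_0$. Then
$$\mathcal N=\{(y,t):y\in Y_j^*,\ \varepsilon(y)\le t\le1\}\ \cup\ \Pi_j^*$$
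is open in $V_j/\Gamma'$. By (b), its complement has dimension at most $n-8j-1$.

We now use the gluing theorem, in the following form ([22], [6, §§7.2–7.3]; for orientations, [5] and [6, §7.1]).

> Consider triples consisting of a regular irreducible instanton on $X$, a point of $X$, and a smooth charge-$m$ instanton on the tangent space at that point, framed by the fibre there. Each triple has a neighbourhood $\mathcal O$ with a continuous family of open embeddings $\gamma_t:\mathcal O\to M\times X$, for small $t>0$. Here $M$ is the moduli space with instanton number larger by $m$. As $t\to0$, $\gamma_t$ converges locally uniformly to the identity of $\mathcal O$, in the sense of the rescaled convergence above. Every instanton sufficiently close to the given triple in that sense lies in the image of $\gamma_t$. The embeddings preserve orientation, for a fixed orientation of $U_m$.

Apply this with $m=l-j$. The rescaling function in (b) only reparametrizes $t$. So $\Pi_j^*$ has local collars, and $\mathcal N$ is an oriented topological manifold with boundary $Y_j^*-Y_j'^*-\Pi_j^*$. Every class of degree $n-8j$ on $V_j/\Gamma'$ vanishes on the complement of $\mathcal N$, so it comes from $H^*_c(\mathcal N)$. Its integral over $\partial\mathcal N$ is zero, which proves (11).

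### Completion of the induction

Let $z\in H^*_\Gamma(Y)$, and pull it back to $V$. For each of the three subfamilies, form the difference
$$\langle(\mathcal P^1c)z,[\,\cdot_0]\rangle-\sum_{j<l}\langle F_jz,[\,\cdot_j]\rangle .$$
It vanishes for $Y'$ by induction. By (11), its values for $Y$ and $\Pi$ are equal.

Let $u$ generate $H^2(BS^1)$, and let $c_o=-\frac14p_1(P_o)$. The cone bundle $C$ retracts equivariantly to its vertex section $Y_l$. By Lemma 5, the classes $c_1,c_2,c$ of the $\Gamma'$-family $C$ are therefore
$$c_1+2u,\qquad c_2+c_1u+u^2,\qquad c_o+l\,(c_2+c_1u+u^2),$$
where $c_1,c_2$ now refer to $Y$. So on $\Pi$, both $\mathcal P^1c$ and the $F_j$ are universal polynomials in $c_o,c_1,c_2,u$.

The equivariant integral of a power of $u$ over $\hat U_{l-j}$ is a universal element of
$$H^*(BSO(3)\times BU(2))=\mathbb F_p[c_o,c_1,c_2].$$
Integrating along the fibres thus expresses the difference for $\Pi$ as $\langle F_lz,[Y_l]\rangle$, where $F_l$ is a universal polynomial of degree $2p+2-8l$ in $c_o,c_1,c_2$. On $Y_l$ we have $c_o=c-lc_2$, so $F_l$ is a polynomial in $c,c_1,c_2$. This proves (10), and with it Proposition 6. ∎

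## 7. The congruences

We now prove Proposition 3. Let $p\ge11$, and for the moment keep the assumptions of section 6, which allow $b^+=1$. Take a homogeneous integral $z\in\mathbb A(X)$ of degree at most $5p$, and choose $k$ with
$$\dim M_k=2p-2+\deg z<8(p-1).$$
If there is no such $k$, every term below vanishes for degree reasons.

By (8) and the Cartan formula, $\mathcal P^1c$ has no component along $\omega$. So the left side of Proposition 6 is zero.

On the right side, Lemma 5 shows that $\iota_j^*$ sends
$$c\mapsto c+jc_2,\qquad x\mapsto x+j\omega,\qquad e_i\mapsto e_i+j\,\mathrm{PD}(e_i).$$
Hence
$$\iota_j^*z=z+j\sum(\partial_iz)\,\mathrm{PD}(e_i)+\big(j\,\partial_xz+\tfrac12j^2\Delta z\big)\,\omega .$$
The degree of $F_j$ is divisible by 4, so $F_j$ has no term linear in $c_1$ alone. Thus $\iota_j^*F_j$ is a monomial $A_j(c)$ of degree $\frac{p+1}2-2j$ in $c$, plus universal multiples of $c_1^2$ and $c_2$. Moreover
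$$A_j(c)=A_j(x)+A_j'(x)\sum e_i\times e^i+\big((k-j)A_j'(x)+\tfrac12A_j''(x)\,\Omega\big)\,\omega .$$

Put $A=\sum A_j$. This polynomial has degree exactly $(p+1)/2$. Modulo $p$ we have
$$\sum j^rA_j=\theta^rA,\quad\text{where }\theta=\tfrac14-\tfrac12x\partial_x,$$
and the dimension formula gives
$$4kz=(N+2x\partial_x+3\chi_h-1)z.$$
By (9), Proposition 6 says that $D^w$ vanishes modulo $p$ on
$$kA'z-(\theta A)'z+\tfrac12A''\Omega z+(\theta A)'Nz+(\theta A)\,\partial_xz+\tfrac12(\theta^2A)\,\Delta z,$$
plus the terms in $c_1^2[X]=2\chi+3\sigma$ and $c_2[X]=\chi$. Multiply by 4, and put $\Xi=A+4(x^2-4)A''$. The result is
$$D^w\Big(\big[A\partial_x+2A''(H+x)+\tfrac18\Xi\Delta+\chi\Lambda_1+\sigma\Lambda_2\big]z\Big)\equiv0,\tag{12}$$
for universal polynomials $\Lambda_1,\Lambda_2\in\mathbb F_p[x]$ of degree at most $(p-1)/2$.

### Finding the universal polynomials

We test (12) on rational surfaces. Let $X$ be $S^2\times S^2$ or its blow-up at one point. Let $\alpha,\beta$ be the classes of the two factors, and put $w=\xi=\alpha-p\beta$.

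The wall $\xi^\perp$ contains ample classes, and $-K_X$ is ample, so the wall is *good* in the sense of [12]. Let $\delta$ be the wall-crossing term of $\xi$. Higher odd multiples of $\xi$ do not contribute in degrees below $8(p-1)$. In that range $\delta$ is a difference of Donaldson invariants for two generic metrics, so it satisfies (12).

We use Göttsche's formula [11], proved unconditionally for good walls of projective surfaces in [12]. Let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta constants and let $E_2=1-24q-\cdots$ be the Eisenstein series. Put
$$\vartheta=\theta_2\theta_3,\qquad x=\frac{\theta_2^4+\theta_3^4}{\vartheta^2},\qquad\tau=\frac13\Big(x-\frac{E_2}{\vartheta^2}\Big).$$
Up to a constant fourth root of unity,
$$\delta(e^{h+\lambda x})=8\Big[q^{-\xi^2/8}\,\vartheta^{-3}\,\theta_4^{\sigma+8}\exp\Big(\lambda x+\frac{\tau Q(h)}2+\frac{i\,\xi\cdot h}\vartheta\Big)\Big]_{q^0}.\tag{13}$$

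We draw two consequences from (13). The first comes from its leading term: $\delta$ vanishes in degrees below $2(2p-3)$, and
$$\delta(x^n\beta^r)\ \text{ is, up to sign, a power of 2 when }2n+r=2p-3.\tag{14}$$

For the second, put $s=x/2-\tau$. The classical differential equations of Halphen and Ramanujan give
$$x^2-4=\frac{\theta_4^8}{\vartheta^4},\qquad q\frac{dx}{dq}=-\frac{(x^2-4)\vartheta^2}4,$$
$$(x^2-4)\frac{\vartheta'}\vartheta=-s,\qquad(x^2-4)\tau'=\frac{x^2-4}4-s^2,$$
where primes denote $d/dx$. It follows that $a=-4i\vartheta s$ has $a'=-i\vartheta$ and satisfies (1) and (2). Since $\chi_h=1$, formula (13) says that $\delta$ is a constant multiple of the functional $\varphi_{G_\xi}$ of Lemma 4, formed with Laurent series in $q^{1/8}$. That lemma gives $\delta\circ R_a=0$.

When $\chi_h=1$, equation (1) and its derivative give
$$R_az=L(2a''z),\qquad L=H-2(x^2-4)\partial_x-5x.$$
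As $a''$ is an invertible Laurent series, we conclude that $\delta\circ L=0$.

Now subtract $\delta(L(2A''z))=0$ from (12). This leaves
$$\delta\big(\Xi\,(\partial_x+\tfrac18\Delta)z+\Xi_0z\big)\equiv0,\qquad\Xi_0=\chi\Lambda_1+\sigma\Lambda_2+12xA''+4(x^2-4)A'''.$$

Suppose $\Xi$ and $\Xi_0$ are not both zero. Let $e=\max(\deg\Xi-1,\deg\Xi_0)$, so that $-1\le e\le(p-1)/2$. Let $\gamma$ and $\gamma_0$ be the coefficients of $x^{e+1}$ in $\Xi$ and of $x^e$ in $\Xi_0$. For $n=1,2$, take
$$z=x^n\beta^r,\qquad r=2p-3-2(n+e)\ge0.$$
Then $\deg z\le5p$, and $\Delta z=0$ because $\beta^2=0$. By (14), $n\gamma+\gamma_0=0$ in $\mathbb F_p$ for both values of $n$. So $\gamma=\gamma_0=0$, a contradiction.

Thus $\Xi=0$, which says that $A$ satisfies (1). Differentiating (1), we can rewrite $\Xi_0=0$ as
$$\chi\Lambda_1+\sigma\Lambda_2=A'-4xA''.$$
This holds for both $(\chi,\sigma)=(4,0)$ and $(5,-1)$. Hence $\Lambda_1=\Lambda_2=\frac14(A'-4xA'')$, and the operator in (12) is exactly $R_A$. We take $A_p=A$.

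### The general case

Let $X$ and $w$ be arbitrary as in Proposition 3. Put $\tilde X=X\#\overline{\mathbb{CP}}{}^2$, with exceptional class $E$. The class $w+E$ is odd on a sphere. The intersection form of $\tilde X$ is odd and indefinite, hence diagonal. As $b^+$ is odd, it has a characteristic vector of square $2\chi(\tilde X)+3\sigma(\tilde X)$. So $\tilde X$ is almost complex, and the congruence holds for $\tilde X$, $w+E$ and $Ez$ when $p$ is large.

Blowing up does not change $\chi_h$, and
$$H_{\tilde X}(Ez)=E\,H_Xz-(E^3+xE)z .$$
The blow-up formula [10] gives, for $z\in\mathbb A(X)$ and with a fixed sign,
$$D^{w+E}_{\tilde X}(Ez)=\pm D^w_X(z),\qquad D^{w+E}_{\tilde X}\big((E^3+xE)z\big)=0 .$$
So the congruence holds for $X$. This proves Proposition 3, and completes the proof of Theorem 1. ∎

## 8. Questions

Theorem 1 does not identify the numbers $n_K$. According to [18], each should be a Seiberg–Witten invariant multiplied by a sign and a power of 2. In the case of simple type the prediction is $2n_K=2^{2+(7\chi+11\sigma)/4}SW(K)$. Our relations hold separately for each basic class, so they cannot detect these constants. The method of section 6 may apply to the links of reducible $SO(3)$ monopoles, but there one must also control the cokernel of the Dirac operator on each bubble.

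We have not decided whether a manifold with $b_1=0$ and $b^+>1$ can fail to have simple type. By Theorem 1, this is now the question of whether some basic class has $K^2>2\chi+3\sigma$. For a given manifold, the answer can be read from the set of basic classes alone.

## References

1. A. Bojko, W. Lim and M. Moreira, *Virasoro constraints on moduli of sheaves and vertex algebras*, arXiv:2210.05266.
2. D. van Bree, *Virasoro constraints for moduli spaces of sheaves on surfaces*, arXiv:2109.04889.
3. Z. Chen, *On the exponential type conjecture*, preprint, 2024.
4. S. K. Donaldson, *Instantons and geometric invariant theory*, Comm. Math. Phys. **93** (1984).
5. S. K. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. **26** (1987).
6. S. K. Donaldson and P. B. Kronheimer, *The geometry of four-manifolds*, Oxford Univ. Press, 1990.
7. P. M. N. Feehan and T. G. Leness, *An SO(3)-monopole cobordism formula relating Donaldson and Seiberg–Witten invariants*, Mem. Amer. Math. Soc. **256** (2018).
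8. P. M. N. Feehan and T. G. Leness, *Superconformal simple type and Witten's conjecture*, Adv. Math. **356** (2019).
9. R. Fintushel and R. J. Stern, *Donaldson invariants of 4-manifolds with simple type*, J. Differential Geom. **42** (1995).
10. R. Fintushel and R. J. Stern, *The blowup formula for Donaldson invariants*, Ann. of Math. **143** (1996).
11. L. Göttsche, *Modular forms and Donaldson invariants for 4-manifolds with $b_+=1$*, J. Amer. Math. Soc. **9** (1996).
12. L. Göttsche, H. Nakajima and K. Yoshioka, *Instanton counting and Donaldson invariants*, J. Differential Geom. **80** (2008); arXiv:math/0606180.
13. L. Göttsche, H. Nakajima and K. Yoshioka, *Donaldson = Seiberg–Witten from Mochizuki's formula and instanton counting*, Publ. RIMS **47** (2011).
14. M. Kashiwara and P. Schapira, *Sheaves on manifolds*, Springer, 1990.
15. P. B. Kronheimer and T. S. Mrowka, *Recurrence relations and asymptotics for four-manifold invariants*, Bull. Amer. Math. Soc. **30** (1994), 215–221.
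16. P. B. Kronheimer and T. S. Mrowka, *Embedded surfaces and the structure of Donaldson's polynomial invariants*, J. Differential Geom. **41** (1995).
17. E. Lerman, *Symplectic cuts*, Math. Res. Lett. **2** (1995).
18. G. Moore and E. Witten, *Integration over the $u$-plane in Donaldson theory*, Adv. Theor. Math. Phys. **1** (1997).
19. V. Muñoz, *Basic classes for four-manifolds not of simple type*, Comm. Anal. Geom. **8** (2000); arXiv:math/9811089.
20. V. Muñoz, *Higher type adjunction inequalities for Donaldson invariants*, Trans. Amer. Math. Soc. **353** (2001); arXiv:math/9901046.
21. V. Muñoz, *Donaldson invariants of non-simple type 4-manifolds*, Topology **41** (2002); arXiv:math/9909165.
22. C. H. Taubes, *Self-dual connections on 4-manifolds with indefinite intersection matrix*, J. Differential Geom. **19** (1984).
23. E. Witten, *Monopoles and four-manifolds*, Math. Res. Lett. **1** (1994).
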